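\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cp{{\mathbb{CP}}}
\def\MV{{\rm MinVol}}
\def\Vol{{\rm Vol}}

\begin{document}
\title{The vanishing and the values of the minimal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n=14$ and for $n\geq 16$ the closed $n$-manifolds with zero minimal volume do not form a recursively enumerable set. Hence no structure whose presence can be confirmed by a finite computation characterizes the manifolds whose volume collapses with bounded curvature.

We also study which numbers occur as minimal volumes. For $n\geq 10$ we show that the minimal volumes of closed connected $n$-manifolds are dense in $[0,\infty)$, and that every element of $[0,\infty]$ is the minimal volume of a connected open $n$-manifold. These results rest on an asymptotic subadditivity property of the minimal volume, which holds in all dimensions $n\geq 3$.
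\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a connected oriented smooth manifold without boundary. Its {\it minimal volume} $\MV(M)$, introduced by M. Gromov \cite{Gr2}, is the infimum of $\Vol(M,g)$ over the complete metrics $g$ with sectional curvature $|K|\leq 1$.

Two basic problems about this invariant go back to Gromov and are among those raised by M. Berger in \cite[Chapter 11]{Be}. The {\it vanishing problem} asks for a description of the closed manifolds with $\MV(M)=0$. The {\it value problem} asks which numbers occur as minimal volumes in a given dimension. Gromov's gap conjecture, that $0$ is isolated among them, is a small part of the second problem.

The model for an answer to the vanishing problem is the work of J. Cheeger and Gromov \cite{CG2}. They proved that the injectivity radius of a closed manifold can be made uniformly small with $|K|\leq1$ exactly when there is an $\mathcal F$-structure of positive rank, and that a {\it polarized} $\mathcal F$-structure gives $\MV(M)=0$. Conversely, small volume yields a polarized structure in dimension three, in dimension four by a theorem of X. Rong \cite{Ro}, and under a diameter bound by a theorem of Cheeger and Rong \cite{CR}. In general polarized structures are not expected to be the exact answer (see \cite[Section 1]{So}), but one could hope that some more flexible structure is.

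A. Nabutovsky and S. Weinberger \cite{NW} proved a result which implies that the vanishing of the minimal volume is undecidable in odd dimensions $n\geq5$. This does not affect that hope: the word problem is also undecidable, and yet every trivial word has a finite proof of its triviality. In Section \ref{vanishing} we show that zero minimal volume has no such finite certificates.

\medskip
\noindent{\bf Theorem A.} {\it Let $n=14$ or $n\geq16$, and fix a Turing machine. There is an algorithm which constructs from each input $w$ a closed $n$-manifold $M_w$ such that $\MV(M_w)=0$ if and only if the machine does not halt on $w$. In particular, the closed $n$-manifolds with zero minimal volume do not form a recursively enumerable set.}
\medskip

Here closed smooth manifolds are coded by finite data in any of the usual ways, as in \cite{NW}.

For the simplicial volume the value problem was studied by N. Heuer and C. L\"oh. In dimensions $n\geq4$ they showed that closed manifolds give a dense set of values \cite{HL1} and that open manifolds give all values \cite{HL2}. An essential point there is additivity under connected sums. The minimal volume is not even subadditive: L. Bessi\`eres \cite{Bes} proved that it strictly increases when a closed hyperbolic manifold of dimension $\geq 3$ is changed by a connected sum. In Section \ref{sums} we prove that subadditivity is restored when the topology is large compared with the volume. We write $b_1$ for the first Betti number, which may be infinite.

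\medskip
\noindent{\bf Theorem B.} {\it Given $n\geq3$ and $V_0,\varepsilon>0$ there is $b$ with the following property. If $M$ and $M'$ are $n$-manifolds with minimal volume at most $V_0$ and with $b_1\geq b$, then
\[\MV\big(M\# M'\#(S^2\times S^{n-2})\big)\leq \MV(M)+\MV(M')+\varepsilon.\]}

With this we determine in Section \ref{values} the closure of the set of values for closed manifolds, and the set itself for open ones.

\medskip
\noindent{\bf Theorem C.} {\it For $n\geq10$ the minimal volumes of closed connected oriented $n$-manifolds are dense in $[0,\infty)$.}

\medskip
\noindent{\bf Theorem D.} {\it For $n\geq10$ every $t\in[0,\infty]$ is the minimal volume of a connected oriented open $n$-manifold.}
\medskip

In particular the gap conjecture fails in these dimensions. Our methods do not reach the value problem for $5\leq n\leq9$, and they do not identify the countable set of values taken by closed manifolds.

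None of this behaviour is detected by entropy. By the results of G. Paternain and J. Petean \cite{PP} on $\mathcal T$-structures we get:

\medskip
\noindent{\bf Corollary.} {\it Theorems A and C remain true for the class of manifolds which have zero minimal entropy and collapse with sectional curvature bounded from below.}
\medskip

The following example shows the mechanism behind the proofs. Multiply lengths by $\lambda$ in the first factor of $T^2\times T^2$ and by $\lambda^{-1}$ in the second. This changes neither the volume nor the norm of the curvature $da_1\wedge dx_1+da_2\wedge dx_2$ of the Poincar\'e line bundle, while the hypersurface lying over a curve in the first factor gets area $O(\lambda^{-1})$. So cutting and regluing along such hypersurfaces costs nothing. By Rokhlin's lemma almost all of the first factor is made of $N$ pieces which are equivalent under $SL(2,\Z)$. If we multiply everything by a surface, we can therefore trade $N$ copies of that surface for any surface bordant to their union. A homology class of small $\ell^1$-seminorm is converted in this way into a manifold of small volume.

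\section{Preliminaries on smoothing and bounded cohomology}

All manifolds are oriented. The letter $C$ denotes positive constants which depend only on the dimension, unless we say otherwise.

\subsection{Smoothing}\label{smoothing}

Let $g$ be complete with $|K|\leq1$ and let $\varepsilon>0$. By \cite{Sh,Ka} and a rescaling, there is a metric $g'$ with $e^{-\varepsilon}g\leq g'\leq e^{\varepsilon}g$ and $|K|\leq1$, for which the $j$-th derivative of the curvature tensor is bounded in terms of $n$, $j$ and $\varepsilon$.

We smooth functions as in \cite{CG1}. Fix a smooth $\rho\geq0$, supported in $[0,1)$ and equal to $1$ near $0$. For $0<r\leq1/2$ let $\mathcal S_rf(x)$ be the mean of $f\circ\exp_x$ with respect to the measure $\rho(|\cdot|/r)\exp_x^*{\rm dvol}$ on $T_xM$. For $y$ near $x$ one can compute $\mathcal S_rf(y)$ in the unit ball of $T_xM$, with the pulled back metric and the kernel $\rho(d(\tilde y,\cdot)/r)$. Differentiating the kernel gives, for $j=1,2$,
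\begin{equation}\label{mean}
|\nabla^j\mathcal S_rf|(x)\leq C(n,r)\int_{B(0,r)}|f\circ\exp_x|.
\end{equation}
When the derivatives of the curvature are bounded, a similar estimate holds for every $j$. The operator $\mathcal S_r$ is positive, fixes constants and commutes with isometries.

\subsection{Extending and shrinking metrics}\label{shrink}

\begin{Lemma}\label{extend}
Let $W$ be compact, let $h$ be a metric on $\partial W$ with $|K|\leq\Lambda$ and let $\varepsilon>0$. Then $W$ has a metric with $|K|\leq\Lambda+\varepsilon$ which equals $h+dt^2$ near $\partial W$.
\end{Lemma}

\begin{proof}
Extend $h+dt^2$ arbitrarily and multiply lengths by a large $\lambda$. Then attach a collar $dt^2+f(t)^2h$, where $f$ decreases very slowly from $\lambda$ to $1$.
\end{proof}

The lemma gives no control on the volume. We make up for this by {\it shrinking a flat factor}. Suppose that a metric is a product near a boundary $T\times B$, where $T$ is a flat torus. For any $0<\delta<1$ we can attach a cylinder $dt^2+f(t)^2g_T+g_B$, where $f$ decreases from $1$ to $\delta$, is constant near the ends, and satisfies $|f'|,|f''|\leq f$ and $\int f\leq C$. The new curvatures are at most $1$ in absolute value. The volume added is at most $C\,\Vol(T\times B)$, whatever $\delta$ is.

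\subsection{A lower bound for the minimal volume}

Let $k$ be $2$ or $4$ and suppose that $m=n-2k-4\geq2$. Let $s(M)\in H^{2k+4}(M;\R)$ be the characteristic class $\sum x_i^{k+2}$, where the total Pontryagin class is $\prod(1+x_i^2)$. Set
\[\nu_k(M)=\sup\,\langle s(M)\cup f^*\beta,[M]\rangle .\]
The supremum is over countable groups $\Gamma$, maps $f:M\to B\Gamma$ which are constant outside a compact set, and bounded classes $\beta\in H^m_b(\Gamma;\R)$ of norm at most $1$. We regard $f^*\beta$ as a class with compact support. The next estimate is essentially Gromov's \cite{Gr2}. We include a proof since we need it for open manifolds.

\begin{Proposition}\label{lower}
$\nu_k(M)\leq C\,\MV(M)$.
\end{Proposition}

\begin{proof}
Let $g$ be complete, of finite volume and with $|K|\leq1$. The principal $\Gamma$-bundle $\widehat M\to M$ given by $f$ has a section outside a compact set. Choose a smooth, locally finite, equivariant partition of unity $\phi=(\phi_\gamma)_{\gamma\in\Gamma}$ on $\widehat M$, such that $\phi_1$ is the characteristic function of that section outside a larger compact set. Represent $\beta$ by a homogeneous alternating cocycle $c$ with $|c|\leq2$. The form
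\[\theta(\phi)=\sum c(\gamma_0,\dots,\gamma_m)\,\phi_{\gamma_0}\,d\phi_{\gamma_1}\wedge\dots\wedge d\phi_{\gamma_m}\]
descends to a closed form with compact support which represents $f^*\beta$.

Let $\psi_\gamma=\mathcal S_{1/2}\phi_\gamma$. This is another equivariant partition of unity, and $\sum_\gamma|d\psi_\gamma|\leq C$ by (\ref{mean}). Hence $|\theta(\psi)|\leq C$. The linear homotopy from $\phi$ to $\psi$ gives $\theta(\psi)-\theta(\phi)=d\eta$ with $\eta$ bounded. The Chern--Weil form $\sigma$ of $s(M)$ satisfies $|\sigma|\leq C$. Both $\sigma\wedge\eta$ and its differential are integrable, so the latter has integral zero by Gaffney's theorem \cite{Ga}. Therefore $\int\sigma\wedge\theta(\phi)=\int\sigma\wedge\theta(\psi)\leq C\,\Vol(M,g)$.
\end{proof}

If $X$ is a closed hyperbolic manifold, the cup product with its bounded volume class shows that
\begin{equation}\label{product}
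\nu_k(M\times X)\geq c(X)\,\nu_k(M),\qquad c(X)>0.
\end{equation}

\subsection{Commuting conjugates}\label{conj}

For $m=2,3$ we fix a finitely presented perfect group $G$ and a closed hyperbolic $m$-manifold $S_0$ with a map to $BG$. For $m=2$, $G$ is the $(2,3,7)$ triangle group and $S_0$ covers the corresponding orbifold. For $m=3$, $S_0$ is a hyperbolic integral homology sphere and $G=\pi_1(S_0)$. Let $z_0\in H_m(G;\Z)$ be the class of $S_0$. A multiple $\beta_0$ of the volume class has norm at most $1$ and satisfies $\langle\beta_0,z_0\rangle=c_0>0$.

Commuting conjugates are a familiar source of vanishing results for seminorms (see for instance \cite{Ko}). We need the following quantitative form.

\begin{Lemma}\label{divide}
Let $\iota:G\to\Gamma$ be a homomorphism.
\begin{enumerate}
\item If there are $h_1,\dots,h_N\in\Gamma$ such that the groups $h_j\iota(G)h_j^{-1}$ commute pairwise, then $N\iota_*z_0$ is represented by a map $S_0\to B\Gamma$.
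\item Suppose that a group $\bar H$ acts on a finite set $I$, and that some homomorphism $\Gamma\to G^I\rtimes\bar H$ carries $\iota$ to the inclusion of one factor. Then there is $\beta\in H^m_b(\Gamma;\R)$ of norm at most $1$ with $\langle\beta,\iota_*z_0\rangle=c_0/|I|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $H_1(G;\Z)=0$ and $m\leq3$, the K\"unneth formula gives $H_m(G^N)=H_m(G)^N$. So the diagonal image of $z_0$ is the sum of its images in the $N$ factors. The first item follows on applying the homomorphism $(g_j)\mapsto\prod h_j\iota(g_j)h_j^{-1}$.

For the second item, let $c$ be a homogeneous cocycle for $\beta_0$. On elements $(g_j,h_j)$ of $G^I\rtimes\bar H$ the formula $|I|^{-1}\sum_{i\in I}c(g_0(i),\dots,g_m(i))$ defines a homogeneous cocycle with the same bound as $c$. Pull it back to $\Gamma$.
\end{proof}

\section{Torus bundles and metrics of small volume}\label{bundles}

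\begin{Definition}
A field of characters of rank $k$ on a manifold $Y$ is a flat bundle $Z\to Y$ with fibre $T^k$ and structure group $SL(k,\Z)$, together with a smooth section $a$ of the dual torus bundle. It is trivial over a subset if the bundle is trivialized there and $a=0$.
\end{Definition}

The Poincar\'e line bundle is the quotient of $\R^k\times T^k\times\C$ by the maps $(a,x,\zeta)\mapsto(a+l,x,e^{2\pi i\langle l,x\rangle}\zeta)$, $l\in\Z^k$, with the connection $d-2\pi i\langle a,dx\rangle$. It is invariant under $SL(k,\Z)$. Hence a field of characters defines a Hermitian line bundle with connection $L\to Z$, whose Chern form is
\[\Omega=da_1\wedge dx_1+\dots+da_k\wedge dx_k.\]
Let $E(Y)={\mathbb P}(L\oplus\C^2)$. This is a $\cp^2$-bundle over $Z$, of dimension $\dim Y+k+4$. A homotopy of the section $a$ does not change its diffeomorphism type. We write $a^*\omega=da_1\wedge\dots\wedge da_k$, a well defined closed form on $Y$. From now on $k$ is $2$ or $4$.

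\begin{Lemma}\label{class}
The integral of $s(E(Y))$ over the fibres of $E(Y)\to Y$ is $\pm(k+3)\,k!\,[a^*\omega]$.
\end{Lemma}

\begin{proof}
Let $c=[\Omega]$ and let $\xi$ be the hyperplane class, so that $\xi^2(\xi+c)=0$. Since $s$ is additive, $s(E(Y))=s(Z)+(\xi+c)^{k+2}+2\xi^{k+2}$. The integrals of the three terms over the fibres of $E(Y)\to Z$ are $0$, $(k+1)c^k$ and $2c^k$. Finally $\Omega^k=\pm k!\,a^*\omega\wedge dx_1\wedge\dots\wedge dx_k$.
\end{proof}

We now describe the cutting and regluing. It uses the following data.
\begin{enumerate}
\item A compact $k$-manifold $Q$ with a field of characters of rank $k$, trivial near $\partial Q$.
\item A compact $k$-manifold $R$ whose boundary consists of two faces $\partial_0R$ and $\partial_1R$, and orientation preserving embeddings $\phi_1,\dots,\phi_N:R\to Q$ with disjoint images. We require that $\phi_j^{-1}(\partial Q)=\partial_0R$ and that $\phi_j(\partial_1R)$ is transverse to $\partial Q$. The face $\partial_0R$ may be empty.
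\item Trivializations of the flat bundle over the sets $\phi_j(R)$, agreeing with the given one along $\partial Q$, in which all the maps $a\circ\phi_j$ are equal to one map $a_R:R\to T^k$.
\item Closed Riemannian $m$-manifolds $S'$ and $S$ with $|K|\leq1$, and an oriented bordism $V$ from $N$ copies of $S'$ to $S$.
\end{enumerate}
Let $Q_0$ be the closure of $Q\setminus\bigcup\phi_j(R)$. Form the closed manifold
\begin{equation}\label{Y}
Y=(S'\times Q_0)\cup(V\times\partial_1R)\cup(S\times R)\cup Y_1,
\end{equation}
where the $j$-th copy of $S'\times\partial_1R$ is attached by means of $\phi_j$, and $Y_1$ is any compact manifold which fills in the remaining boundary. By (3), $Y$ inherits a field of characters, which we take to be trivial on $Y_1$.

\begin{Definition}
A sequence of complete manifolds $(M_i,g_i)$ with $|K|\leq1$ has a wide collapse if there are points $x_i$ such that $\Vol\,B(x_i,1)\to0$ and $(M_i,g_i,x_i)$ converges, in the pointed Gromov--Hausdorff sense, to a space of dimension at least $2$.
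\end{Definition}

\begin{Proposition}\label{cut}
For every $\varepsilon>0$ the manifold $E(Y)$ has a sequence of metrics with $|K|\leq1$, with a wide collapse, and with volume at most
\[C\Big(\Vol(S)\int_R|a_R^*\omega|+\Vol(S')\int_{Q_0}|a^*\omega|\Big)+\varepsilon .\]
\end{Proposition}

\begin{proof}
Choose two-sided collars of the hypersurfaces $\phi_j(\partial_1R)$, compatible with the maps $\phi_j$ and with a collar of $\partial Q$. Compose $a$ with a map which is monotone on the collar lines and collapses a smaller collar. This is a homotopy which changes neither of the two integrals. So we may assume that $a$ is constant along the collar lines.

Choose a smooth family $h$ of flat metrics of volume one on the fibres of $Z\to Q$, which is the standard one near $\partial Q$ and near each $\phi_j(R)$ in the given trivializations. Let $h^*$ be the dual family. Choose a metric $\gamma_0$ on $Q$ which is a product on the collars and for which $\phi_j^*\gamma_0$ does not depend on $j$. Put
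\[\gamma=h^*(da,da)+\tau\gamma_0,\qquad\tau>0.\]
Then $\gamma$ has the same two properties, and its volume element tends to $|a^*\omega|$ as $\tau\to0$. Fix a small $\tau$.

Use the flat connection to define the metrics $\lambda^2\gamma+\lambda^{-2}h$ on $Z$. For $\lambda=1$ the choice of $\gamma$ gives $|\Omega|\leq C$. The local substitution $x=\lambda^2x'$ turns the metric into $\lambda^2(\gamma+h)$ and $\Omega$ into $\lambda^2\Omega$. Hence $|\Omega|\leq C$ for all $\lambda$, while $|\nabla\Omega|$ and the curvature of $Z$ tend to zero as $\lambda\to\infty$.

Give $E(Q)$ the connection metric with totally geodesic Fubini--Study fibres. By O'Neill's formulas $|K|\leq C$ for large $\lambda$. The volume lying over a domain of $Q$ is a fixed multiple of its $\gamma$-volume. The area lying over a hypersurface of $Q$ is $O(\lambda^{-1})$. The parts $E(\phi_j(R))$ are isometric to one another, and the metric is a product over the collars.

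Give $V$ a metric with $|K|\leq2$ by Lemma \ref{extend}. The product metrics on
\[S'\times E(Q_0),\qquad V\times E(\partial_1R),\qquad S\times E(R)\]
then fit together smoothly. The middle piece has volume $O(\lambda^{-1})$, and the other two give the main terms of the estimate.

It remains to add $E(Y_1)=Y_1\times T^k\times\cp^2$. Its boundary has received a product metric with $|K|\leq C$ and area $O(\lambda^{-1})$. Extend the metric over $Y_1$ by Lemma \ref{extend}, and shrink the flat factor $T^k$ until the volume over $Y_1$ is negligible. This costs $O(\lambda^{-1})$.

Finally rescale by a dimensional constant and let $\lambda\to\infty$. Over an interior point of $Q_0$ the unit balls have volume $O(\lambda^{-k})$, and any limit space has a $1$-Lipschitz map onto $\R^k$. So a subsequence has a wide collapse.
\end{proof}

The sets $R$ will come from ergodic theory. Fix a hyperbolic matrix $A\in SL(k,\Z)$.

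\begin{Lemma}\label{tower}
For $N\geq2$ and $\eta>0$ there is a finite disjoint union $R'\subset T^k\setminus\{0\}$ of closed balls such that $AR',\dots,A^NR'$ are disjoint and cover a set of measure at least $1-\eta$.
\end{Lemma}

\begin{proof}
Rokhlin's lemma gives a measurable set whose $N$ images are disjoint and have total measure greater than $1-\eta$. We may take it compact. The images of a small open neighbourhood are still disjoint, and finitely many disjoint balls fill that neighbourhood up to arbitrarily small measure. The fixed point $0$ cannot belong to it.
\end{proof}

We first apply this when the manifold is allowed to depend on $N$. This simpler case is all that Theorems C and D require.

\begin{Proposition}\label{small}
Let $n\geq10$. For every $N\geq2$ there is a closed connected $n$-manifold $E_N$ with $\nu_2(E_N)\geq1/(CN)$, which carries a sequence of metrics with $|K|\leq1$, with volume at most $C/N$ and with a wide collapse.
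\end{Proposition}

\begin{proof}
By (\ref{product}) we may assume that $n$ is $10$ or $11$, since we can multiply by a fixed hyperbolic manifold. Let $k=2$ and $m=n-8$. Let $\iota$ be the inclusion of one factor in $\Gamma=G^N\rtimes\Z/N$. Oriented bordism agrees with homology in degrees $2$ and $3$. So by Lemma \ref{divide} there is a connected bordism $V\to B\Gamma$ from $N$ copies of $S'=S_0$, each mapped by $\iota$, to one copy $S$ of $S_0$.

Let $Q=T^2$, with the trivial bundle and with $a$ the identity map. Let $R=R'$ be given by Lemma \ref{tower} with $\eta=1/N$, and let $\phi_j=A^j$. Over $\phi_j(R)$ change the trivialization by $A^{-j}$, so that (3) holds. The manifold $Y$ of (\ref{Y}) is connected, with $Y_1$ empty, and we set $E_N=E(Y)$. Both integrals in Proposition \ref{cut} are at most $1/N$, which gives the metrics.

The map to $B\Gamma$ and the field of characters extend over the bordism $(S'\times T^2\times[0,1])\cup(V\times R)$ from $S'\times T^2$ to $Y$. Hence, with $\beta$ as in Lemma \ref{divide},
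\[\langle[a^*\omega]\cup\beta,[Y]\rangle=\langle[a^*\omega]\cup\beta,[S'\times T^2]\rangle=c_0/N.\]
Lemma \ref{class} now gives the bound on $\nu_2$.
\end{proof}

\section{Collapsing a fixed manifold: Proof of Theorem A}\label{vanishing}

With tori of rank four there is enough room to do the regluing, for all $N$, without changing the manifold. In this section $m=2$ and $k=4$.

\begin{Proposition}\label{fixed}
From a finite presentation of a group $\Gamma$ and a homomorphism $\iota:G\to\Gamma$ one can construct a closed connected $14$-manifold $M$ with the following properties.
\begin{enumerate}
\item $\nu_4(M)\geq\langle\beta,\iota_*z_0\rangle$ for every $\beta\in H^2_b(\Gamma;\R)$ of norm at most $1$.
\item If $N\iota_*z_0$ is represented by a closed hyperbolic surface $S$, then $\MV(M)\leq C\,\Vol(S)/N$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $Q$ be $T^4\#(S^1\times S^3)$ with an open ball removed from the second summand. Take the flat bundle which is trivial on the first summand and whose dual has monodromy $A$ around $S^1$. Let $a$ map an open subset $U$ of the first summand diffeomorphically onto $T^4\setminus\{0\}$, preserving orientation, and let $a=0$ elsewhere.

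Let $S'=S_0$. Take the connected sum of $S'\times D^4$ with one copy of $S^1\times S^5$ for each generator of $\Gamma$. Do surgery on interior circles to impose the relators of $\Gamma$ and to identify the generators of $\pi_1(S')$ with their images under $\iota$. With suitable framings we get a spin $6$-manifold $Y_1$ with $\partial Y_1=S'\times S^3$ and $\pi_1(Y_1)=\Gamma$. Set
\[Y=(S'\times Q)\cup Y_1,\qquad M=E(Y),\]
where the field of characters is pulled back from $Q$ on the first piece and is trivial on $Y_1$. All these steps are effective.

The map $Y_1\to B\Gamma$ extends over $S'\times Q$ through the projection to $S'$, and $\int_Qa^*\omega=1$. So the first item follows from Lemma \ref{class}. We prove the second in three steps.

\smallskip
{\it Step 1: a spin bordism in $Y_1$.} The map $S\to B\Gamma$ lifts to $Y_1$. The kernel of $H_2(Y_1)\to H_2(\Gamma)$ consists of spherical classes, so we can choose the lift to represent $N[S']$. Give $S'$ the spin structure induced by $Y_1$ and the product normal framing, and give $S$ any spin structure. The kernel of $\Omega_2^{\rm spin}(Y_1)\to H_2(Y_1)$ is annihilated by $4$. So after replacing $N$ by $4N$ and $S$ by four copies of itself, there is a connected spin bordism $V\to Y_1$ from $\partial_-V=N$ copies of $S'$ to $S$. It is built on $\partial_-V$ with handles of index $1$ and $2$.

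\smallskip
{\it Step 2: joining the tower to $\partial Q$.} Let $\eta>0$, take $R'$ from Lemma \ref{tower}, and regard the sets $A^jR'$ as subsets of $U$. For each ball $B$ of $R'$ fix a point $y\in\partial B$ and a path $\sigma$ in $T^4$ from $y$ to $0$, constant near its ends.

Join $A^jy$ to $\partial Q$ by an arc $c_j$, and transport the trivialization from $\partial Q$ to $A^jB$ along it. By letting $c_j$ wind around $S^1$ we can arrange that $a\circ A^j$ is the inclusion of $B$ in this trivialization. By letting $c_j$ first follow a suitable loop in $U$, we can also arrange that $a\circ c_j$ is homotopic to $\sigma$ with fixed ends. Since $Q$ has dimension four, all these arcs can be taken embedded, disjoint, and disjoint from the balls except at their initial points.

Now compose $a$ with a self-map of $Q$ which collapses a neighbourhood of each $A^jy$ to that point and a thin tube $[0,1]\times D^3$ around each $c_j$ onto $c_j$. We take this map to be a smooth limit of an isotopy which preserves $\partial Q$ and the balls, and which acts in the same way on all the $A^jB$. The integrals of $|a^*\omega|$ over the balls and over their complement do not change.

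On each tube $a$ now depends only on the first coordinate. Replace it there by $(t,\zeta)\mapsto H_j(t,|\zeta|)$, where $H_j$ is a homotopy of paths, constant near their ends, which equals $\sigma$ for $|\zeta|\leq2/3$ and the old path near $|\zeta|=1$. This is a homotopy of the section. The new section has rank at most two on the tubes, so $a^*\omega$ vanishes there.

Let $R$ be $R'$ with a tube of radius $1/2$ attached to each ball, and let $\partial_0R$ consist of the free ends of these tubes. We have obtained embeddings $\phi_j:R\to Q$ as in Section \ref{bundles}, with
\[\int_R|a_R^*\omega|\leq1/N,\qquad\int_{Q_0}|a^*\omega|\leq\eta .\]
Moreover $\partial_0R$ is a union of $3$-discs, and $R\cong\partial_0R\times[0,1]$ up to corners.

\smallskip
{\it Step 3: the regluing does not change $M$.} The maps $\phi_j$ embed $\partial_-V\times\partial_0R$ in $\partial Y_1$. We claim that this extends to an embedding of $V\times\partial_0R$ in $Y_1$. Take one copy of the map $V\to Y_1$ for each disc of $\partial_0R$. In general position these maps form an immersion which embeds the collars of $\partial_-V$ together with the cores of the handles, because $2+2<6$. Since $V$ can be isotoped into any neighbourhood of that set, we get disjoint embeddings. Their normal bundles have rank three, and have spin structures which extend those of the framings along $\partial_-V$. As there are no handles of index greater than two, the framings extend. This proves the claim.

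Thus $Y$ contains
\[U_-=(\partial_-V\times R)\cup(V\times\partial_0R),\]
which is one part of the boundary of $V\times R$. Replace it by the other part,
\[U_+=(V\times\partial_1R)\cup(S\times R).\]
The resulting manifold $Y'$ has the form (\ref{Y}). Since $R\cong\partial_0R\times[0,1]$, the manifold $V\times R$ is a product cobordism from $U_-$ to $U_+$ relative to the boundary. The field of characters extends over it by means of $a_R$. Hence $E(Y')$ is diffeomorphic to $M$, and Proposition \ref{cut} gives
\[\MV(M)\leq C\big(\Vol(S)/N+\eta\,\Vol(S')\big).\]
Now let $\eta\to0$.
\end{proof}

We next need groups which fall under one or the other item of Lemma \ref{divide} according to the behaviour of a machine. The idea of obtaining a finite quotient from a halting computation goes back to A. Slobodskoi \cite{Sl}. We first do this for rings.

\begin{Lemma}\label{ring}
Fix a Turing machine. From an input $w$ one can construct a finite presentation of a unital ring $\mathcal R$, on a fixed set of generators, with an idempotent $e$ and a unit $y$, such that:
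\begin{enumerate}
\item if the machine does not halt on $w$, then $ey^{-j}e=0$ for all $j\geq1$;
\item if it halts, then $e$ is non-zero in a finite quotient of $\mathcal R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that the tape is one-sided. Record the computation in $\Z^2$ as follows. Row $j\geq1$ contains the configuration at time $j$, starting at $(0,j)$. It is written as a word between two end markers, with the state attached to the scanned letter, and each row is one cell longer than the previous one. To this finite alphabet add two symbols, {\it start} and {\it run}. A {\it fact} is a pair $(c,z)$ consisting of a symbol and a cell. A {\it rule} says that for every $z$ the facts $(c_1,z+z_1),\dots,(c_r,z+z_r)$, where $r\geq1$, imply $(c,z)$. We use the following finitely many rules.
\begin{itemize}
\item The symbol {\it start} writes the initial configuration for $w$ in the row above it.
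\item A letter carrying a non-halting state gives {\it run} in its own cell, and {\it run} passes to any horizontally adjacent cell which contains a letter.
\item The letters of the next row are written by the transition function from at most three adjacent letters, provided that their cells carry {\it run}.
\end{itemize}
Let $\mathcal D$ be the set of facts which follow from {\it start} at the origin. If the machine does not halt, then $\mathcal D$ contains {\it run} at $(0,j)$ for all $j\geq1$. If it halts, then $\mathcal D$ is finite.

Let $\mathcal R$ be generated by commuting units $x,y$ and by an element $p_c$ for each symbol $c$. Write $p_c(i,j)=x^iy^jp_c\,y^{-j}x^{-i}$ and $e=p_{start}$. Impose the relations $e^2=e$ and $e\,p_{run}=0$, and for each rule the relation
\[(1-p_c)\,p_{c_1}(z_1)\cdots p_{c_r}(z_r)=0.\]
By induction, $p_c(z)e=e$ for every $(c,z)\in\mathcal D$. If the machine does not halt, this gives $y^{-j}e=p_{run}\,y^{-j}e$ for $j\geq1$, and so $ey^{-j}e=0$.

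If the machine halts, repeat $\mathcal D$ with a large period $q$ in both directions. The resulting set of facts is closed under the rules, and no cell carries both {\it start} and {\it run}. So $\mathcal R$ acts on the functions $(\Z/q)^2\to\Z/2$, with $x$ and $y$ acting by translations and $p_c$ by multiplication by the characteristic function of the cells which carry $c$. The element $e$ acts non-trivially.
\end{proof}

\noindent{\it Proof of Theorem A.} Let $H={\rm St}_4(\mathcal R)$ be the Steinberg group. It has generators $x_{ij}(r)$, for $1\leq i\neq j\leq4$ and $r\in\mathcal R$, which are additive in $r$. They satisfy $[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')$ for $i\neq l$, and $x_{ij}(r)$ commutes with $x_{i'j'}(r')$ when $j\neq i'$ and $i\neq j'$. By a theorem of S. Krsti\'c and J. McCool \cite{KM}, ${\rm St}_4$ of a finitely presented ring is finitely presented. A presentation of $H$ can be computed from $w$: take a fixed presentation for the free ring on our generators, and add the relator $x_{12}(r)$ for each defining relator $r$ of $\mathcal R$.

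Let $H_0\subset H$ be generated by the $x_{ij}(r)$ with $i,j\geq2$. By the commutator relation it is generated by those in which $r$ is $1$ or a generator of $\mathcal R$. Let $h=x_{31}(e)$, and let $\Gamma$ be the quotient of $G*H$ by the relations
\[[G,H_0]=1,\qquad[G,hGh^{-1}]=1.\]
This group is finitely presented. Let $\iota:G\to\Gamma$ be the natural map, and let $M_w$ be given by Proposition \ref{fixed}.

Suppose that the machine does not halt, and put $h_j=x_{21}(y^je)$. For $i<j$ we have $h_i^{-1}h_j=x_{21}(u)$ with $u=(y^j-y^i)e$. Here $ue=u$, and $ey^{-j}u=e$ by Lemma \ref{ring}. So conjugation by $x_{32}(ey^{-j})$ takes $x_{21}(u)$ to $x_{31}(e)x_{21}(u)$, and conjugation by $x_{23}(-u)$ takes this to $x_{31}(e)$. Thus $h_i^{-1}h_j\in H_0hH_0$, and the groups $h_j\iota(G)h_j^{-1}$ commute pairwise. Lemma \ref{divide} and Proposition \ref{fixed} give $\MV(M_w)\leq C\,\Vol(S_0)/N$ for every $N$. Hence $\MV(M_w)=0$.

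Suppose that the machine halts. Let $\bar H$ be the image of $H$ in the $4\times4$ matrices over the finite ring of Lemma \ref{ring}, and let $I$ be the orbit of the first basis vector. This vector is fixed by $H_0$ and moved by $h$. So sending $G$ to the corresponding factor defines a homomorphism $\Gamma\to G^I\rtimes\bar H$. Lemma \ref{divide} and Proposition \ref{fixed} give $\nu_4(M_w)>0$, and $\MV(M_w)>0$ by Proposition \ref{lower}.

For $n\geq16$ multiply by a fixed closed hyperbolic manifold of dimension $n-14$ and use (\ref{product}). The last assertion of the theorem follows because the inputs on which a universal machine does not halt are not recursively enumerable. \qed

\section{Connected sums in the collapsed part: Proof of Theorem B}\label{sums}

The difficulty in Theorem B is that we know nothing about the metrics which almost realize the minimal volume. We will show that a large Betti number forces them to have a wide collapse, and that a wide collapse leaves room for a connected sum. In this section $n\geq3$ and manifolds are connected.

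A {\it standard tube} in $M$ is an embedding of $S^1\times D^{n-1}$ of the form $(\theta,t,y)\mapsto\psi((2+t)e^{i\theta},y)$, where $\psi:\C\times\R^{n-2}\to M$ is an embedding. Let $M^\circ$ be the complement of the interior of such a tube, so that $M^\circ=M\#(D^2\times S^{n-2})$.

\begin{Definition}
Consider the complete metrics on $M^\circ$ with $|K|\leq1$ which near the boundary are the product of a circle, a metric on $S^{n-2}$ and an interval. Let $v(M)$ be the limit, as $\varepsilon\to0$, of the infimum of the volumes of those whose boundary has area at most $\varepsilon$.
\end{Definition}

Let $M_0,M_1,\dots$ be a finite or infinite sequence of $n$-manifolds. Remove a locally finite family of disjoint balls, one for each $M_j$, from $S^{n-1}$ in the finite case and from $\R^{n-1}$ in the infinite case. Call the result $W$ and set
\[\natural_jM_j=(S^1\times W)\cup\bigcup_jM_j^\circ .\]
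The gluings are the identity on $S^1$, are linear on $S^{n-2}$, and match the orientations. For two manifolds, $M\natural M'=M\#M'\#(S^2\times S^{n-2})$. A tube $S^1\times D^{n-1}$ in $S^1\times W$ can be moved into one of the copies of $D^2\times S^{n-2}$, so it is again standard. Hence $\natural$ is commutative and associative, and finitely many terms can be split off an infinite sum.

\begin{Lemma}\label{add}
$\MV(M)\leq v(M)$ and $v(\natural_jM_j)\leq\sum_jv(M_j)$. If $n\geq10$, then $\nu_2(\natural_jM_j)\geq\sum_j\nu_2(M_j)$.
\end{Lemma}

\begin{proof}
Fix $\varepsilon>0$. Take a metric on $M_j^\circ$ which almost realizes $v(M_j)$ and has very small boundary area. Shrink the circle to length $\delta_j$ as in Subsection \ref{shrink}. Then attach the product of this circle with a metric on $S^{n-2}\times[0,1]$, given by Lemma \ref{extend}, which ends in the unit sphere. For all small $\delta_j$ we get a metric with $|K|\leq1+\varepsilon$ and volume at most $v(M_j)+2^{-j}\varepsilon$.

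Attaching the product of the circle with a disc, again with a metric from Lemma \ref{extend}, proves the first inequality after a rescaling. For the second, write $W$ minus one more ball as a chain of spheres with three holes. Give them all the same metric, with $|K|\leq1+\varepsilon$ and unit spheres as boundary. Multiply the $j$-th one by a circle of length $\delta_j$, and shrink the circle between consecutive ones. If the $\delta_j$ are small and decrease fast enough, then the volume added and the area of the free boundary are less than $\varepsilon$.

For the last inequality take maps $f_j:M_j\to B\Gamma_j$ and classes $\beta_j$ for finitely many $j$. We may assume that $f_j$ is equal to the base point outside a compact set and on a ball containing the tube. These maps define a map from $\natural_jM_j$ to the classifying space of the free product of the $\Gamma_j$. In degrees $\geq2$, bounded classes on the factors of a free product are the restrictions of a class whose norm is the maximum of their norms \cite{Gr2,BBFIPP}. The number given by this class is the sum of the numbers given by the $\beta_j$.
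\end{proof}

The use of Sard's theorem in the next proof is in the spirit of the chopping theorem of Cheeger and Gromov \cite{CG3}.

\begin{Proposition}\label{window}
If $(M_i,g_i)$ has a wide collapse and bounded volume, then $\limsup\big(v(M_i)-\Vol(M_i,g_i)\big)\leq0$.
\end{Proposition}

\begin{proof}
We may pass to subsequences. The hypothesis survives a uniformly bi-Lipschitz change of the metrics, so by Subsection \ref{smoothing} we may assume that all derivatives of the curvature are bounded independently of $i$. In this proof constants may depend on the sequence, but not on $i$. By the Bishop--Gromov inequality, $\Vol\,B(x_i,\ell)\to0$ for every $\ell$.

The limit $X$ is an Alexandrov space of dimension at least two, so some open subset of it has a chart given by distance functions \cite{BGP}. Hence there are $z_1,z_2\in X$ such that $(d_{z_1},d_{z_2})$ maps some topological disc in $X$ homeomorphically onto a round disc in $\R^2$. Choose points $z_1^i,z_2^i\in M_i$ converging to them and put
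\[f_i=(\mathcal S_rd_{z_1^i},\mathcal S_rd_{z_2^i}):M_i\to\R^2.\]
These maps are proper and have uniformly bounded derivatives. They subconverge to a map $f:X\to\R^2$ within $2r$ of $(d_{z_1},d_{z_2})$. Fix $r$ so small that the image of $f$ contains an open disc $D_0$.

The sets $f_i^{-1}(D_0)$ lie in balls $B(x_i,\ell_0)$, which are covered by a bounded number of unit balls $B(y_{i\alpha},1)$. On the ball of radius two in $\R^n$, the maps $f_i\circ\exp_{y_{i\alpha}}$ and the pulled back metrics subconverge smoothly. Choose $c\in D_0$ which is a regular value of all the limit maps. One of them takes the value $c$. By compactness there is a disc $D$ centred at $c$ such that, for large $i$, the set $f_i^{-1}(D)$ is non-empty and $df_i$ has a uniformly bounded right inverse on it.

Let $F_i$ be a component of $f_i^{-1}(c)$. It is closed and has uniformly bounded curvature. The horizontal lifts of the radii of $D$ give an embedding $F_i\times D\to M_i$. It is defined by flows of vector fields with uniformly bounded derivatives. So the pulled back metric is uniformly equivalent to the product metric and has uniformly bounded derivatives with respect to it. In particular $\Vol(F_i)\to0$. With a cutoff function on $D$ we make the metric equal to the product over a smaller disc $D'$, keeping the curvature bounded.

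Next replace the flat metric on $D'$ by a rotationally symmetric one, unchanged near $\partial D'$, which contains a cylinder $S^1_\delta\times[0,1]$ of circumference $\delta$. By letting the circles shrink exponentially on both sides of the cylinder, we keep the curvature and the area bounded independently of $\delta$. Now $M_i$ contains $S^1_\delta\times([0,1]\times F_i)$. Remove a ball from the second factor. This removes a standard tube from $M_i$. Give what is left of the second factor a metric by Lemma \ref{extend}, with a unit sphere as the new boundary. Choose $\delta=\delta_i$ so small that the volume of this piece and the boundary area tend to zero.

We have built a metric on $M_i^\circ$ with $|K|\leq\Lambda$, where $\Lambda\geq1$ is independent of $i$. It differs from $g_i$ only in the part coming from $B(x_i,\ell_0)$, and the volume of that part tends to zero.

It remains to restore the curvature bound. Let $\chi_i:M_i\to[0,1]$ be $\ell^{-1}$-Lipschitz, equal to $1$ on $B(x_i,\ell_0+1)$ and zero outside $B(x_i,\ell_0+1+\ell)$. Put $u_i=\frac12\log\Lambda\cdot\mathcal S_{1/2}\chi_i$. This function is constant on $B(x_i,\ell_0)$, so it makes sense on $M_i^\circ$. By (\ref{mean}) its gradient and Hessian are $O(\ell^{-1})$. Given $\varepsilon>0$, we can therefore fix $\ell$ so that multiplying our metric by $e^{2u_i}$ gives $|K|\leq1+\varepsilon$ everywhere. The factor is at most $\Lambda$, and it equals $1$ outside a set whose volume tends to zero. After a rescaling we get $v(M_i)\leq(1+\varepsilon)^{n/2}\Vol(M_i,g_i)+o(1)$, since for each $i$ the length $\delta_i$ can be taken as small as we like.
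\end{proof}

Call $x$ a {\it fork} if it is the midpoint of a minimal segment of length $2$ and there is a point $x'$ with $d(x,x')=1/10$ whose distance to each end of the segment is at least $1$. A limit of forks is a fork. An Alexandrov space of dimension at most one has no forks.

\begin{Lemma}\label{fork}
Given $V_0,v_0>0$ there is $b$ such that every complete $n$-manifold with $|K|\leq1$, volume at most $V_0$ and $b_1\geq b$ contains a fork $x$ with $\Vol\,B(x,1)<v_0$.
\end{Lemma}

\begin{proof}
Fix $p\in M$. We first find many critical points of the distance from $p$. Let $\gamma_1,\gamma_2,\dots$ be a short basis of $\pi_1(M,p)$ in the sense of Gromov \cite{Gr1}: each $\gamma_j$ is a shortest element outside the subgroup generated by the previous ones. It has at least $b$ terms, and at most $C$ of them have length $\leq2$. Let $2l_j$ be the length of $\gamma_j$. The midpoint of the corresponding geodesic loop is at distance $l_j$ from $p$, for otherwise $\gamma_j$ would be a product of two shorter elements (cf. \cite{Sor}). So this midpoint is critical.

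A ball of radius $10$ contains the midpoints of at most $C$ loops with $l_j>1$. To see this, lift those loops to segments from $g_j\tilde p$ to $g_j\gamma_j\tilde p$ with midpoints in one ball of radius $10$ in the universal covering. On each segment mark the midpoint and the two points at distance $1$ from it. If there were too many segments, then by the Bishop--Gromov inequality two of them, with indices $j<j'$, would have corresponding marked points within $1/100$ of each other. Then $|l_j-l_{j'}|\leq1/100$, and both $g_j^{-1}g_{j'}$ and $\gamma_j^{-1}g_j^{-1}g_{j'}\gamma_{j'}$ would be shorter than $\gamma_j$. This would put $\gamma_{j'}$ in the subgroup generated by $\gamma_1,\dots,\gamma_j$.

Let $T$ consist of $p$ and the points $x$ with $\Vol\,B(x,1)\geq v_0$. The $10$-neighbourhood of $T$ is covered by a number of balls of radius $1/200$ which is bounded in terms of $n$, $V_0$ and $v_0$. So if $b$ is large there are many critical points $q_j$ outside this neighbourhood, at mutual distances at least $10$. Let $\alpha_j:[0,L_j]\to M$ be a minimal geodesic from $p$ to $q_j$, and let $t_j$ be the last time at which it is at distance $2$ from $T$. Then $2\leq t_j\leq L_j-8$. If $b$ is large enough, two of the points $\alpha_j(t_j)$ are within $1/100$ of each other. Label them so that $L_1\leq L_2$. Then $|t_1-t_2|\leq1/100$, and the function
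\[\Delta(t)=d(\alpha_1(t),\alpha_2(t))\]
is at most $1/50$ at $t_2$. If $\Delta(t)=1/10$ for some $t$ with $t_2\leq t\leq\min(L_1,L_2-1)$, then $\alpha_2(t)$ is a fork outside $T$, as one sees by comparing distances to $p$.

Suppose that this never happens. Then $\Delta(L_1-1)<1/10$, and $d(q_1,q_2)\geq10$ gives $L_2\geq L_1+7$. Hence also $\Delta(L_1)<1/10$, and $z=\alpha_2(L_1+1)$ satisfies $d(q_1,z)\leq1.1$. Since $q_1$ is critical, some minimal geodesic from $q_1$ to $p$ makes an angle at most $\pi/2$ with a minimal geodesic from $q_1$ to $z$. Let $y$ be its point at distance $1$ from $q_1$. Toponogov's theorem gives $\cosh d(y,z)\leq\cosh1\,\cosh1.1<\cosh2$. So $d(p,z)<(L_1-1)+2$, a contradiction.
\end{proof}

\begin{Corollary}\label{equal}
Given $V_0,\varepsilon>0$ there is $b$ such that $v(M)\leq\MV(M)+\varepsilon$ whenever $\MV(M)\leq V_0$ and $b_1(M)\geq b$. If $b_1(M)=\infty$, then $v(M)=\MV(M)$.
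\end{Corollary}

\begin{proof}
Otherwise there are counterexamples $M_i$ with $b_1(M_i)\geq i$. Take metrics $g_i$ with $|K|\leq1$ and volume at most $\MV(M_i)+1/i$. Lemma \ref{fork} gives forks $x_i$ with $\Vol\,B(x_i,1)\to0$. So a subsequence has a wide collapse, and this contradicts Proposition \ref{window}. The second statement follows from the first and Lemma \ref{add}.
\end{proof}

Theorem B follows at once, since $\MV(M\natural M')\leq v(M)+v(M')$ by Lemma \ref{add}.

\section{The set of minimal volumes: Proofs of Theorems C and D}\label{values}

Let $n\geq10$ and write $\nu=\nu_2$. We have $\nu\leq C\,v$ by Proposition \ref{lower} and Lemma \ref{add}. By Propositions \ref{small} and \ref{window} there is a constant $C_0$ such that
\begin{equation}\label{EN}
v(E_N)\leq C_0\,\nu(E_N),\qquad\nu(E_N)>0,\qquad\lim_{N\to\infty}v(E_N)=0.
\end{equation}
Let $P$ be the product of a closed hyperbolic surface with $T^{n-2}$. Shrinking the torus gives a wide collapse, so $v(P)=0$.

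\medskip
\noindent{\it Proof of Theorem C.} Let $t\geq0$ and $\varepsilon>0$. Choose the genus of the surface so that $b_1(P)$ is at least the number $b$ of Corollary \ref{equal} for $V_0=t+\varepsilon$. Choose $N$ with $v(E_N)\leq\varepsilon$. Put $M_0=P$ and $M_{l+1}=M_l\natural E_N$. By Lemma \ref{add},
\[v(M_0)=0,\qquad v(M_{l+1})\leq v(M_l)+\varepsilon,\qquad C\,v(M_l)\geq l\,\nu(E_N).\]
So there is a first $l$ with $v(M_l)>t$, and it satisfies $v(M_l)\leq t+\varepsilon$. Since $b_1(M_l)\geq b$, Corollary \ref{equal} gives $|\MV(M_l)-t|\leq\varepsilon$. \qed

\medskip
\noindent{\it Proof of the Corollary.} The manifolds $E(Y)$ have a non-trivial circle action, given by scalar multiplication on $L$. So do their products with other manifolds, as well as $P$ and $S^2\times S^{n-2}$. By \cite[Theorem 5.9]{PP} their connected sums admit $\mathcal T$-structures. By \cite[Theorems A and B]{PP} a closed manifold with a $\mathcal T$-structure has zero minimal entropy and collapses with curvature bounded from below. \qed

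\medskip
\noindent{\it Proof of Theorem D.} For $t=\infty$ take the sum of infinitely many copies of $E_2$, for which $\nu=\infty$. Let $t<\infty$. We only know that adding a small summand cannot increase $v$ by much, so we choose the summands as in the proof of Ekeland's variational principle \cite{Ek}.

Let $\mathcal C$ be the class of $n$-manifolds $F$, closed or open, with $v(F)\leq C_0\,\nu(F)$. It contains $P$ and the $E_N$. By Lemma \ref{add} it is closed under finite and infinite sums. Let $M_0$ be the sum of infinitely many copies of $P$, so that $v(M_0)=0$ and $b_1(M_0)=\infty$. Given $M_l$ with $v(M_l)\leq t$, put
\[s_l=\sup\{\nu(F)\;:\;F\in\mathcal C,\ v(M_l\natural F)\leq t\}.\]
The manifold $F=P$ is admissible, and $s_l\leq Ct$. Choose an admissible $F_{l+1}$ with $\nu(F_{l+1})\geq s_l/2$, and let $M_{l+1}=M_l\natural F_{l+1}$. Then $\sum_{j\leq l}\nu(F_j)\leq\nu(M_l)\leq Ct$ for all $l$. In particular $s_l\to0$.

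Let $M$ be the sum of $M_0,F_1,F_2,\dots$, and let $T_l\in\mathcal C$ be the sum of the $F_j$ with $j>l$. For every $l$ we have $M=M_l\natural T_l$, and hence
\[v(M)\leq t+C_0\sum_{j>l}\nu(F_j).\]
So $v(M)\leq t$. Suppose that $v(M)<t$. By (\ref{EN}) there is $N$ with $v(M\natural E_N)\leq t$. Then $T_l\natural E_N$ is admissible at step $l$, so $s_l\geq\nu(E_N)>0$ for all $l$. This is a contradiction. Therefore $v(M)=t$. Since $b_1(M)=\infty$, Corollary \ref{equal} gives $\MV(M)=t$. \qed

\end{document}
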